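\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}\newtheorem{example}[theorem]{Example}
\newcommand{\F}{\mathbb F}
\newcommand{\bY}{\mathbf Y}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}
\title[Nearly quadratic sumset estimates]
{Nearly quadratic sumset estimates for multiplicative subgroups of arbitrary finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11B30; Secondary 11T30, 11P70, 94A17}
\keywords{finite field, multiplicative subgroup, sumset, entropy}

\begin{document}
\begin{abstract}
Let $A\le\F_q^\times$ be a multiplicative subgroup lying in no proper subfield, and write $|A|=q^{1/L}$. We show that
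\[
 |A+A|\ge \tfrac13|A|^{2-C/\log(2L)}
\]
with $C$ absolute. Thus the exponent $2-\varepsilon$ holds throughout a range $|A|\le q^{c(\varepsilon)}$, whatever the characteristic and extension degree. For subgroups of polynomial size, the earlier exponents were $3/2$ in general and $5/3$ in prime fields. The proof uses entropy. Its main point is that a short additive relation in $\pm A$ which fails after inversion can replace the torsion hypothesis in the method of Gowers, Green, Manners and Tao.
\end{abstract}
\maketitle

\section{Introduction}

A small multiplicative subgroup of a finite field is expected to have few additive coincidences, so that its sumset is nearly as large as the number of pairs allows. Throughout, $p$ is prime and
\[
 q=p^f,\qquad A\le\F_q^\times,\qquad t=|A|\ge2 .
\]
Cochrane, Cochrane and Spencer \cite{CCS} recently proved that $|A+A|\ge\frac18t^{3/2}$ when $\F_p(A)=\F_q$ and $t<q^{2/3}$. They asked for the best uniform bound for small subgroups. They also raised the possibility of the exponent $2-\varepsilon$ in prime fields, and showed that in general fields one cannot exceed $5/3$ at $t\approx q^{1/2}$.

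We show that the uniform exponent tends to $2$ as $\log t/\log q$ tends to $0$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. If $\F_p(A)=\F_q$ and $t=q^{1/L}$, then for every $g\in\F_q^\times$,
\[
 |A+gA|\ge\tfrac13\,t^{\,2-C/\log(2L)} .
\]
\end{theorem}

The cases $g=\pm1$ are the sumset and the difference set. Nothing is assumed about $p$, $f$, the parity of $t$, or the sizes of the intersections of $A$ with subfields. Two ranges deserve separate mention.

\begin{corollary}\label{cor:ranges}
Suppose that $\F_p(A)=\F_q$, and let $\varepsilon,K>0$.
\begin{enumerate}
\item If $t\le q^{c(\varepsilon)}$, where $c(\varepsilon)=2^{-C/\varepsilon}$, then $|A\pm A|\ge\frac13t^{2-\varepsilon}$.
\item If $t\le(\log q)^K$, then $|A\pm A|\gg_K t^2$.
\end{enumerate}
\end{corollary}
\begin{proof}
In (1) we have $\log L\ge C/\varepsilon$. In (2) we may assume that $t$ is large in terms of $K$. Then $L\ge t^{1/(2K)}$, and so $t^{C/\log(2L)}\le2^{2CK}$.
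\end{proof}

There is also an inverse formulation: any power saving in the size of $A+A$ is accounted for by a subfield of polynomial size.

\begin{corollary}
Let $A$ be any subgroup of $\F_q^\times$ with $|A+A|<\frac13t^{2-\varepsilon}$, where $\varepsilon>0$. Then $A$ lies in a subfield with at most $t^{1/c(\varepsilon)}$ elements.
\end{corollary}
\begin{proof}
Apply Corollary \ref{cor:ranges}(1) in the field $\F_p(A)$.
\end{proof}

The range in Corollary \ref{cor:ranges}(1) has to shrink with $\varepsilon$.

\begin{example}[{\cite[Section 1]{CCS}}]\label{ex:rank}
Fix $a\ge2$, and take $q=p^{a(a+1)}$ and $A=\F_{p^a}^\times\F_{p^{a+1}}^\times$. Identify $\F_q$ with the $a\times(a+1)$ matrices over $\F_p$. Then $A$ consists of the matrices of rank one, and $A+A$ of those of rank at most two. As $p\to\infty$, we have $L\to(a+1)/2$ and
\[
 |A+A|=t^{2-1/a+o(1)}=t^{2-1/(2L-1)+o(1)}.
\]
\end{example}

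\begin{remark}
We do not determine the true rate of convergence to $2$, which lies between the orders $1/L$ and $1/\log L$. The logarithmic rate is sharp for the extension to $A$-invariant sets in Section \ref{sec:general}. The constant $C$ is effective but very large. In particular, the theorem gives nothing new at $t\approx q^{1/2}$, and it leaves open whether the exponent $2-\varepsilon$ holds in prime fields at that size.
\end{remark}

\subsection{Notation}
Logarithms are to base $2$. Constants implied by $O$, $\gg$ and $\asymp$ are absolute unless a subscript indicates otherwise. We write $H$ for Shannon entropy and $I$ for mutual information, and we put $\Gamma=A\cup(-A)$, which is again a group.

\section{Background and outline of proof}

\subsection{Prior estimates}
Table \ref{tab} lists the earlier results closest to ours. Those for subgroups of polynomial size rest on Stepanov's method, combined in \cite{Hart,VS} with higher energies. Lewko's Szemer\'edi--Trotter theorem \cite{Lewko} now makes real incidence arguments available in characteristic $p$, but in a range governed by $p$ rather than $q$. In characteristic zero, sets with very small product set are known to have nearly quadratic sumsets \cite{Chang}. The proof uses the subspace theorem, which has no counterpart in finite fields.

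\begin{table}[htbp]
\centering\small
\caption{Lower bounds for $|A+A|$ when $A$ generates the field.}\label{tab}
\begin{tabular}{llll}
\toprule
Field & Range & Bound & Reference\\
\midrule
$\F_p$ & $t<\log_3p$ & $\gg t^2$ & see \cite[Table 1]{CCS}\\
$\F_p$ & $t\ll p^{1/2}$, $t$ even & $t^{5/3-o(1)}$ & \cite{VS}\\
$\F_p$ & $t\le p^{5/9-o(1)}$ & $t^{8/5-o(1)}$ & \cite{Hart}\\
$\F_p$ & $t<p^{2/3}$ & $\gg t^{3/2}$ & \cite{HBK}\\
$\F_q$ & $t<q^{2/3}$ & $t^{3/2}/8$ & \cite{CCS}\\
$\F_q$ & $t\le q^{c(\varepsilon)}$ & $t^{2-\varepsilon}/3$ & Corollary \ref{cor:ranges}\\
$\F_q$ & $t\le(\log q)^K$ & $\gg_K t^2$ & Corollary \ref{cor:ranges}\\
\bottomrule
\end{tabular}
\end{table}

Our method descends from the proof of the polynomial Freiman--Ruzsa conjecture in bounded torsion by Gowers, Green, Manners and Tao \cite{GGMT,GGMT2}. From their work we take the minimization of entropic doubling, the comparison of sums with fibres, and the use of row and diagonal sums of an array. Abbe, Sandon, Shashkov and Viazovska \cite{ASSV} combined their theorem with a symmetry group in the study of Reed--Muller codes. Cohen \cite{Cohen} showed that a set $B\subseteq\F_2^n$ with $|B+B|\le|B|^{2-\varepsilon}$ has large intersection with a subspace of dimension $O_\varepsilon(\log|B|)$. Our passage between small and nearly maximal doubling is inspired by his result.

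\subsection{Why the bounded-torsion arguments do not apply directly}
The constants in \cite{GGMT2} depend on $p$, and necessarily so, because of progressions. Multiplicative symmetry alone does not remove this obstruction.

\begin{example}
The group $A=\{\pm1\}$ generates $\F_p$. The interval $[-\sqrt p,\sqrt p]$ is $A$-invariant and has doubling at most $2$, yet its size is far from that of any additive subgroup. Reducing a ball in $\mathbb Z[e^{2\pi i/t}]$ modulo a large prime gives a similar example for each $t$.
\end{example}

In such examples $A$ acts by Euclidean isometries, so the inverse of each element is its adjoint. A short additive relation therefore survives when every term is inverted. This suggests a definition. A \emph{skew relation} is a tuple $(a_0,\dots,a_7)\in\Gamma^8$ with
\begin{equation}\label{eq:skew}
 \sum_i a_i=0,\qquad \sum_i a_i^{-1}\ne0 .
\end{equation}
We call $A$ \emph{admissible} if $\F_p(A)=\F_q$ and either $p=2$ or a skew relation exists. We shall see that one skew relation excludes all examples of the above kind, while a subgroup with no skew relation has a quadratic sumset for elementary reasons.

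\subsection{Outline of proof}
Conditioning destroys the invariance of a single distribution, so we work with random distributions. An \emph{ensemble} on $\F_q$ is a Borel probability measure on the simplex of probability distributions on $\F_q$. To \emph{sample} it, first draw a distribution $\mu$, called the \emph{label}, and then draw an element with law $\mu$. We use the same letter $X$ for an ensemble and for a sample, and we put
\[
 h(X)=\mathbb E\,H(\mu).
\]
The ensemble $X+Y$ has label $\mu*\nu$, where $\mu,\nu$ are independent labels of $X,Y$. An ensemble is \emph{invariant} if the law of its label is unchanged under dilation by each $a\in\Gamma$. Theorem \ref{thm:main} is a consequence of the following proposition.

\begin{proposition}\label{prop:strong}
There is an absolute constant $C_0$ such that, if $A$ is admissible, $L\ge1$, and $X$ is an invariant ensemble with $h(X)\le L^{-1}\log q$, then
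\[
 h(X+X)\ge\Bigl(2-\frac{C_0}{\log(2L)}\Bigr)h(X).
\]
\end{proposition}

We first prove a weaker growth estimate. Write $\sigma(X)=h(X+X)-h(X)$.

\begin{proposition}\label{prop:weak}
There is an absolute constant $c\in(0,1)$ such that, if $A$ is admissible and $X$ is invariant, then
\[
 \sigma(X)\ge c\min\{h(X),\ \log q-h(X)\}.
\]
\end{proposition}

To prove Proposition \ref{prop:weak}, we take an extremal counterexample. Certain linear forms in its samples are then nearly conditionally independent (Section \ref{sec:setup}). We use this fact twice, before and after rescaling by a skew relation, and obtain a variable $U$ of large entropy that is nearly independent of both $V$ and $U+V$ (Section \ref{sec:pair}). Such a pair yields an invariant ensemble with half the value of $\sigma$, contrary to extremality (Section \ref{sec:complete}). Section \ref{sec:boost} derives Proposition \ref{prop:strong} from Proposition \ref{prop:weak}. Only the basic properties of entropy are assumed.

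\section{Proof of Theorem \ref{thm:main}}

\begin{lemma}\label{lem:three}
Let $g,s\in\F_q^\times$. If $x+gz=s$ has three solutions $(x,z)\in A^2$, then a skew relation exists.
\end{lemma}
\begin{proof}
The three solutions $(x_i,z_i)$ are collinear, so the matrix with rows $(1,x_i,z_i)$ has determinant zero. Expanding it gives six elements of $\Gamma$ with sum zero. The sum of their inverses is the determinant with rows $(1,x_i^{-1},z_i^{-1})$.

If this also vanished, we would have $\alpha x_iz_i+\beta z_i+\gamma x_i=0$ for some $(\alpha,\beta,\gamma)\ne0$. The polynomial
\[
 \alpha T(s-T)+\beta(s-T)+\gamma gT
\]
would have the three distinct roots $x_i$, and so would be zero. As $s,g\ne0$, this forces $\alpha=\beta=\gamma=0$. Hence the inverses have nonzero sum, and appending $1$ and $-1$ gives \eqref{eq:skew}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} from Proposition \ref{prop:strong}]
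Suppose first that $A$ is not admissible. By Lemma \ref{lem:three}, each nonzero element has at most two representations in $A+gA$. Zero has at most $t$. Therefore
\[
 |A+gA|\ge\min\{t^2/2,\ (t^2-t)/2+1\}\ge t^2/3 .
\]

Now suppose that $A$ is admissible. Let the label of $X$ be the uniform distribution on one of $A,-A,gA,-gA$, each entry of this list being chosen with probability $1/4$. Then $X$ is invariant and $h(X)=\log t$. For independent labels $\mu,\nu$ we always have $H(\mu*\nu)\le2\log t$, and with probability at least $1/16$ we have $H(\mu*\nu)\le\log|A+gA|$. Thus
\[
 \frac1{16}\log\frac{t^2}{|A+gA|}\le2h(X)-h(X+X)\le\frac{C_0\log t}{\log(2L)},
\]
and we may take $C=16C_0$.
\end{proof}

\section{Preliminary lemmas}

\emph{From now on, every entropy and mutual information is conditional on the labels of all the samples involved.} Conditional laws are understood in the same way.

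If $X$ and $\Omega$ are finite-valued variables constructed from samples, then $(X\mid\Omega)$ is the ensemble whose label is the conditional law of $X$ given $\Omega$ and the labels. Its entropy is $H(X\mid\Omega)$. Ensembles on $\F_q^2$ are defined like those on $\F_q$, with $\Gamma$ acting by scalars.

We shall construct variables from independent samples of invariant ensembles by applying $\F_q$-linear maps and by drawing from conditional laws. Both operations commute with multiplying all samples and labels by one element of $\Gamma$. Hence the ensembles so obtained are invariant. Also, since $-1\in\Gamma$, the negative of a sample is again a sample of the same ensemble.

For independent samples $X,Y$ put $X\wedge Y=(X\mid X-Y)$. For independent samples $X_1,\dots,X_k$ of $X$ put
\[
 X^{*k}=X_1+\dots+X_k,\qquad X^{\wedge k}=(X_1\mid X_1-X_2,\dots,X_1-X_k).
\]
Thus $X^{\wedge j}\wedge X^{\wedge k}=X^{\wedge(j+k)}$. We abbreviate $X^+=X^{*2}$ and $X^-=X^{\wedge2}$. These are the two polarization operations of Ar\i kan \cite{Arikan}. Words are read from the left, so that $X^{+-}=(X^+)^-$.

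The first lemma collects standard facts. Part (2) is the Kaimanovich--Vershik inequality \cite{KV}, and part (4) is a case of the fibring inequality of \cite{GGMT}.

\begin{lemma}\label{lem:basic}
Let $X,Y,Z$ be invariant ensembles.
\begin{enumerate}
\item We have $h(X+Y)\ge h(X)$ and $h(X+Y)+h(X\wedge Y)=h(X)+h(Y)$. In particular, $h(X^\pm)=h(X)\pm\sigma(X)$.
\item We have $h(X+Y+Z)-h(X+Y)\le h(X+Z)-h(X)$. Consequently
\[
 h(X+Z^{*k})\le h(X)+k\bigl(h(X+Z)-h(X)\bigr).
\]
\item The difference $h(X^{\wedge k})-h(X^{\wedge(k+1)})=h(X+X^{\wedge k})-h(X)$ is nonincreasing in $k$.
\item We have $h(X^{-+})\le h(X^{+-})$, or equivalently $\sigma(X^+)+\sigma(X^-)\le2\sigma(X)$.
\item If $Z$ is the equal mixture of the measures $X$ and $Y$, then $h(Z)=\frac12(h(X)+h(Y))$ and $h(Z^-)\ge\frac12h(X\wedge Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), use $H(X+Y)\ge H(X+Y\mid Y)$ and apply the chain rule to $(X-Y,X)$. Part (2) says that $I(Z;X+Y+Z)\le I(Z;X+Z)$, which is data processing. The identity in (3) follows from (1), and its right side can only decrease as more differences are conditioned on. Part (4) is
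\[
 H(X_1+X_2\mid X_1-X_3,\ X_2-X_4)\le H(X_1+X_2\mid X_1+X_2-X_3-X_4).
\]
In (5), two independent labels of $Z$ come from different components with probability $1/2$.
\end{proof}

\begin{lemma}\label{lem:zero}
If $\F_p(A)=\F_q$, and $X$ is invariant with $\sigma(X)=0$, then $h(X)\in\{0,\log q\}$.
\end{lemma}
\begin{proof}
The function $H(\mu*\nu)-H(\mu)$ is continuous and nonnegative, so it vanishes for all $\mu,\nu$ in the support of the ensemble. By strict concavity of entropy, $\mu$ is then invariant under translation by $x-x'$ whenever $\nu(x)\nu(x')>0$. Let $G$ be the additive group generated by all these differences. Each $\mu$ in the support is $G$-invariant and lives on one coset of $G$, so $h(X)=\log|G|$. Since $X$ is invariant, $G$ is a module over $\F_p[A]=\F_q$. Hence $G=\{0\}$ or $G=\F_q$.
\end{proof}

The next lemma is an approximate form of the double Markov lemma of information theory; compare \cite{MMRV}. Conditioning on many copies to remove a correlation is a familiar device, used for example in \cite{RT}.

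\begin{lemma}\label{lem:pin}
Let $Z_1,Z_2,Z_3$ be functions of a finite-valued variable $\bY$, and suppose that
\[
 I(Z_1;Z_2\mid Z_3)\le\varepsilon,\qquad I(Z_1;Z_3\mid Z_2)\le\varepsilon .
\]
Given $\bY$, let $\omega=(\omega_1,\dots,\omega_\ell)$ consist of independent draws from the conditional law of $Z_1$ given $(Z_2,Z_3)$. Then
\[
 I(\omega;\bY\mid Z_2)\le\ell\varepsilon,\qquad
 I(\omega;\bY)\le I(Z_2;Z_3)+2\ell\varepsilon,\qquad
 I(Z_1;Z_2\mid\omega)\le\ell^{-1}I(\omega;\bY).
\]
\end{lemma}
\begin{proof}
Put $E=(Z_2,Z_3)$. Since $H(\omega\mid\bY)=\ell H(Z_1\mid E)$ and $H(\omega\mid Z_2)\le\ell H(Z_1\mid Z_2)$, the first bound holds. In the same way $I(\omega;\bY\mid Z_3)\le\ell\varepsilon$. Hence
\[
 I(\omega;\bY)\le I(\omega;Z_2)+\ell\varepsilon
 \le I(Z_3;Z_2)+I(\omega;Z_2\mid Z_3)+\ell\varepsilon,
\]
which gives the second bound.

Finally, put $\omega_{\ell+1}=Z_1$. The variables $\omega_1,\dots,\omega_{\ell+1}$ are independent and identically distributed given $E$. Therefore
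\[
 I(\omega_i;E\mid\omega_1,\dots,\omega_{i-1})=H(\omega_i\mid\omega_1,\dots,\omega_{i-1})-H(Z_1\mid E)
\]
is nonincreasing in $i$. The first $\ell$ of these terms sum to $I(\omega;\bY)$, and the last is at least $I(Z_1;Z_2\mid\omega)$.
\end{proof}

\section{Proof of Proposition \ref{prop:weak}: initial setup}\label{sec:setup}

Let $0<c<1$, and suppose that Proposition \ref{prop:weak} fails with this constant for some admissible $A$. We shall reach a contradiction when $c$ is sufficiently small. No implied constant depends on $c$.

The invariant ensembles form a compact set in the weak topology, and $h$ and $\sigma$ are continuous on it. Choose an invariant $Y$ minimizing
\[
 \sigma(Y)-c\min\{h(Y),\ \log q-h(Y)\},
\]
and put $h_0=h(Y)$ and $d=\sigma(Y)$. The minimum is negative, so $0<h_0<\log q$. Lemma \ref{lem:zero} then gives $d>0$. By minimality, every invariant $X$ satisfies
\begin{equation}\label{eq:min}
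 \sigma(X)\ge d-c\,|h(X)-h_0| .
\end{equation}

\begin{lemma}\label{lem:words}
Let $w$ be a word of length $n$ with $w_+$ plus signs and $w_-$ minus signs. Then
\[
 h(Y^w)=h_0+(w_+-w_-)d+O_n(cd),\qquad \sigma(Y^w)=d+O_n(cd).
\]
\end{lemma}
\begin{proof}
Use induction on $n$. The two estimates for $w$ give the first estimate for $w+$ and $w-$, by Lemma \ref{lem:basic}(1). Then \eqref{eq:min} gives $\sigma(Y^{w\pm})\ge d-O_n(cd)$. The matching upper bounds follow from Lemma \ref{lem:basic}(4).
\end{proof}

Let $\one=(1,\dots,1)\in\F_q^8$. Write $\pi:\F_q^8\to\F_q^8/\langle\one\rangle$ for the quotient by its $\F_q$-span, and $\Sigma:\F_q^8\to\F_q$ for the coordinate sum.

\begin{lemma}\label{lem:array}
Take an $8\times8$ array of independent samples of $Y$, with columns $\bY_0,\dots,\bY_7$, and put $R=\sum_j\bY_j$. For $\varphi\in\{\pi,\Sigma\}$,
\[
 I(R;\ \varphi\bY_0,\dots,\varphi\bY_7\mid\varphi R)=O(cd).
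\]
\end{lemma}
\begin{proof}
For an invariant $X$, let $\mathbf X_1,\mathbf X_2,\dots$ be vectors in $\F_q^8$ whose entries are independent samples of $X$. Put $E(X)=H(\varphi\mathbf X_1)$ and
\[
 T_n(X)=I(\mathbf Z;\ \varphi\mathbf X_1,\dots,\varphi\mathbf X_n\mid\varphi\mathbf Z),
 \qquad \mathbf Z=\mathbf X_1+\dots+\mathbf X_n .
\]
We have to bound $T_8(Y)$. First,
\begin{align*}
 T_2(X)&=H(\varphi\mathbf X_1,\varphi\mathbf X_2\mid\varphi(\mathbf X_1+\mathbf X_2))-H(\varphi\mathbf X_1\mid\mathbf X_1+\mathbf X_2)\\
 &=2E(X)-E(X^+)-E(X^-).
\end{align*}
Here $E(X)=h(X^{+++})$ when $\varphi=\Sigma$, and $E(X)=8h(X)-h(X^{---})$ when $\varphi=\pi$. In either case, Lemma \ref{lem:words} gives $T_2(X)=O(cd)$ for $X=Y,Y^+,Y^{++}$.

Next let $\mathbf Z'=\mathbf X_{n+1}+\dots+\mathbf X_{2n}$. By the chain rule,
\[
 T_{2n}(X)=T_2(X^{*n})+I(\mathbf Z+\mathbf Z';\ \varphi\mathbf X_1,\dots,\varphi\mathbf X_{2n}\mid\varphi\mathbf Z,\varphi\mathbf Z').
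\]
Replacing $\mathbf Z+\mathbf Z'$ by the pair $(\mathbf Z,\mathbf Z')$ bounds the last term by $2T_n(X)$. Apply this with $X=Y$ and $n=2,4$.
\end{proof}

\section{Constructing the pair \texorpdfstring{$(U,V)$}{(U,V)}}\label{sec:pair}

This is the only section in which the skew relation is used.

\begin{lemma}\label{lem:pair}
There is an invariant ensemble $(U,V)$ on $\F_q^2$ such that
\begin{gather*}
 I(U;V)+I(U;U+V)=O(\sqrt c\,d),\\
 h(U)\ge h_0-O(d),\qquad h(V^{*k})\le h(Y^{*16k})\quad(k\ge1).
\end{gather*}
\end{lemma}

\subsection{Characteristic two}
This case follows \cite{GGMT}. Let $Y_1,\dots,Y_4$ be independent samples of $Y$ with sum $S$. By Lemma \ref{lem:words},
\[
 I(Y_1+Y_2;\ Y_1+Y_3\mid S)=h(Y^{+-})-h(Y^{-+})=O(cd).
\]
Take $(U,V)=(Y_1+Y_2,\,Y_1+Y_3)$ conditioned on $S$. Since $U+V=Y_2+Y_3$, both mutual informations are $O(cd)$ by symmetry. Also $h(U)=h(Y^{+-})\ge h_0-O(d)$ and $h(V^{*k})\le h(Y^{*2k})$.

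\subsection{Odd characteristic: rows and diagonals}
Let $\bY=(Y_{ij})$ be an array of independent samples of $Y$, indexed by $(\mathbb Z/8\mathbb Z)^2$. Define
\[
 R_i=\sum_jY_{ij},\qquad D_k=\sum_jY_{k+j,j},\qquad
 N=\Sigma R=\Sigma D,\qquad P=\pi R,\qquad Q=\pi D .
\]
We claim that
\begin{equation}\label{eq:three}
 I(N;Q\mid P),\quad I(N;P\mid Q),\quad I(P;Q\mid N)\ =\ O(cd).
\end{equation}
Adding a constant to one column adds the same constant to every $D_k$. Thus $Q$ is determined by the images of the columns under $\pi$, and the first bound follows from Lemma \ref{lem:array} with $\varphi=\pi$. The second follows in the same way from the array $(Y_{k+j,j})_{k,j}$, whose row sums are the $D_k$. For the third, take $\varphi=\Sigma$ and the array $(Y_{i,i-k})_{i,k}$, which has row sums $R_i$ and column sums $D_k$.

Since $8\ne0$ in $\F_q$, the pair $(N,P)$ determines $R$. Lemma \ref{lem:words} gives $H(N)=h_0+O(d)$ and $H(P)\le7h(Y^{*16})=7h_0+O(d)$, while $H(R)\ge8h_0$. Hence
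\begin{equation}\label{eq:bounded}
 I(N;P)=I(N;Q)=O(d),\qquad I(P;Q)\le I(P;N)+I(P;Q\mid N)=O(d).
\end{equation}

\subsection{Rescaling by the relation}
Let $a=(a_0,\dots,a_7)$ be a skew relation and put $e=\sum_ia_i^{-1}\ne0$. By invariance, $(a_i^{-1}Y_{ij})$ is also an array of independent samples of $Y$, and its labels carry the same information as those of $\bY$. Its associated variables $\widetilde N,\widetilde P,\widetilde Q$ therefore satisfy \eqref{eq:three} and \eqref{eq:bounded}. Observe that $\widetilde N=\sum_ia_i^{-1}R_i$, and that $\widetilde P$ is equivalent to $R$ modulo $\langle a\rangle$.

Let $\Pi$ be the image of $R$ modulo $\langle\one,a\rangle$. It is a function of $P$. Since $\Sigma a=0$ and $\Sigma\one\ne0$,
\begin{equation}\label{eq:equiv}
 \text{$(N,\Pi)$ and $\widetilde P$ determine each other.}
\end{equation}

Put $\ell=\lceil c^{-1/2}\rceil$. Apply Lemma \ref{lem:pin} to the triple $(P,N,Q)$ to obtain $\omega$, and to the triple $(\widetilde N,\widetilde P,\widetilde Q)$ to obtain $\widetilde\omega$. Take $\omega$ and $\widetilde\omega$ to be independent given $\bY$. Then
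\begin{equation}\label{eq:info}
 I(\omega,\widetilde\omega;\bY)\le I(\omega;\bY)+I(\widetilde\omega;\bY)=O(d),
\end{equation}
and each of
\begin{equation}\label{eq:four}
 I(N;P\mid\omega),\quad I(\omega;\bY\mid N),\quad
 I(\widetilde N;\widetilde P\mid\widetilde\omega),\quad I(\widetilde\omega;\bY\mid\widetilde P)
\end{equation}
is $O(\sqrt c\,d)$.

We check that both near-independences survive conditioning on $\Omega=(\Pi,\omega,\widetilde\omega)$. By \eqref{eq:equiv} and the chain rule,
\begin{align*}
 I(N;P\mid\Omega)&\le I(N;P\mid\Pi,\omega)+I(\widetilde\omega;P\mid\widetilde P,\omega)\\
 &\le I(N;P\mid\omega)+I(\widetilde\omega;\bY\mid\widetilde P),\\
 I(N;\widetilde N\mid\Omega)&\le I(\widetilde P;\widetilde N\mid\widetilde\omega)+I(\omega;\widetilde N\mid\widetilde P,\widetilde\omega)\\
 &\le I(\widetilde P;\widetilde N\mid\widetilde\omega)+I(\omega;\bY\mid N).
\end{align*}
The second and fourth inequalities use that $\Pi$ is a function of $P$, that $N$ is a function of $\widetilde P$, and that $\omega,\widetilde\omega$ are independent given $\bY$. By \eqref{eq:four}, both left sides are $O(\sqrt c\,d)$.

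Now let $(U,V)$ be the pair
\[
 U=eN,\qquad V=8\widetilde N-eN,
\]
conditioned on $\Omega$. As a linear form in $R$, the variable $V$ vanishes at $\one$, so it is a function of $P$. Also $U+V=8\widetilde N$. This proves the first assertion of Lemma \ref{lem:pair}. Because $e\ne0$, equations \eqref{eq:bounded} and \eqref{eq:info} give
\[
 h(U)=H(N\mid\Omega)\ge H(N\mid P)-I(\omega,\widetilde\omega;\bY)\ge h_0-O(d).
\]

Finally, the $a_i$ are not all equal, since their sum is zero. Say $a_i\ne a_j$. For a suitable scalar $\lambda$, the form $V-\lambda(R_i-R_j)$ vanishes at both $\one$ and $a$, and so it is a function of $\Pi$. As $R_i-R_j$ is a sample of $Y^{*16}$, dropping the conditioning gives $h(V^{*k})\le h(Y^{*16k})$. This proves Lemma \ref{lem:pair}. \qed

\section{Completion of the proof of Proposition \ref{prop:weak}}\label{sec:complete}

The following lemma is independent of the choice of $Y$. Its first step is related to the asymmetric Balog--Szemer\'edi--Gowers theorem \cite{TV}. Its second is an entropy analogue of the construction of an invariant subgroup from uniformly commensurable ones \cite{BL}.

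\begin{lemma}\label{lem:decrement}
For every $B\ge1$ there are $K,B'\ge1$ and $\delta>0$ with the following property. Let $h_0\ge0$ and $d>0$. Suppose that $(U,V)$ is an invariant ensemble on $\F_q^2$ with
\begin{gather*}
 I(U;V)\le\delta d,\qquad I(U;U+V)\le\delta d,\\
 h(U)\ge h_0-Bd,\qquad h(V^{*k})\le h_0+Bd\log(2k)\quad(1\le k\le K).
\end{gather*}
Then some invariant ensemble $X$ has $\sigma(X)\le d/2$ and $|h(X)-h_0|\le B'd$.
\end{lemma}
\begin{proof}
Choose successively
\begin{gather*}
 J=\lceil42B\rceil,\qquad m=2^J,\qquad K=(J+1)m,\qquad M=m^J,\\
 \tau=\frac1{JKM},\qquad r=\lceil6B/\tau\rceil,\qquad \delta=\frac{\tau}{2^{r+3}K}.
\end{gather*}

\emph{Step 1: a random walk.} Fix the label of $(U,V)$, and draw $V_0$ from the law of $V$. Given the past, draw $U_i$ from the law of $U$ conditional on $V=V_{i-1}$. Then draw $U_i'$ from the law of $U$ conditional on $U+V=V_{i-1}+U_i$, and put $V_i=V_{i-1}+U_i-U_i'$. The Markov chain $(V_i)$ is stationary. Write $W_n=V_n-V_0$, and average over the label as usual.

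Each draw $U_i$ or $U_i'$ has the law of $U$, and has entropy at least $h(U)-\delta d$ given the past. So a block of $2n$ consecutive draws has mutual information at most $2n\delta d$ with everything preceding it, including $V_0$. It follows that
\begin{equation}\label{eq:walk}
 h(W_n)\ge h(U)-\delta d,\qquad h(W_n^{*k})\le h(V^{*k})+2kn\delta d.
\end{equation}
For the first bound, condition on everything before $U_n'$. For the second, take $k$ independent walks and condition on their starting points. This costs at most $2kn\delta d$, and the sum of the displacements becomes equivalent to the sum of the endpoints.

By \eqref{eq:walk}, $h(W_{2^r})-h(W_1)\le3Bd$. Hence there is a power of two $n<2^r$ with $h(W_{2n})-h(W_n)\le\tau d/2$. Put $W=W_n$ and $W'=V_{2n}-V_n$. These have the same law given the label, and $I(W;W')\le2n\delta d$. Since
\[
 I(W;W+W')=h(W_{2n})-h(W_n)+I(W;W'),
\]
we obtain
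\begin{equation}\label{eq:flat}
 I(W;W')+I(W;W+W')\le\tau d .
\end{equation}
From \eqref{eq:walk} we also have
\begin{equation}\label{eq:Wgrowth}
 h(W)\ge h_0-2Bd,\qquad h(W^{*k})\le h_0+2Bd\log(2k)\quad(k\le K).
\end{equation}
In particular, $\sigma(W)\le6Bd$.

\emph{Step 2: passing to independent labels.} In \eqref{eq:flat} the two variables share a label, whereas $\sigma$ involves independent labels. To bridge the gap, we show that for every invariant $F$ and $Z=W^{*k}$,
\begin{equation}\label{eq:submod}
 h\bigl(Z+(F\wedge W)\bigr)+h(Z+F+W)\le h(Z+F)+h(Z+W)+k\tau d .
\end{equation}
Let $(Z,Z')$ be the sum of $k$ independent copies of $(W,W')$. By \eqref{eq:flat} and data processing, $I(Z;Z')+I(Z;Z+Z')\le k\tau d$. Take further independent samples $F$ of $F$ and $T$ of $W$, and put $E=Z+Z'+F-T$. Then
\[
 h(Z+F)+h(Z+W)\ge H(Z+F,\ Z'-T)=H(E)+H(Z+F\mid E).
\]
The two terms on the right satisfy
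\begin{align*}
 H(E)&\ge H(Z'+F-T\mid Z)\ge h(Z+F+W)-I(Z;Z'),\\
 H(Z+F\mid E)&\ge H(Z+F\mid F-T,\ Z+Z')\ge h\bigl(Z+(F\wedge W)\bigr)-I(Z;Z+Z').
\end{align*}
This proves \eqref{eq:submod}.

Put $\Delta_j(k)=h(W^{*k}+W^{\wedge j})-h(W^{*k})$. By Lemma \ref{lem:basic}, this is nonnegative and nonincreasing in $k$. With $F=W^{\wedge j}$, inequality \eqref{eq:submod} reads
\[
 \Delta_{j+1}(k)\le\Delta_j(k)-\Delta_j(k+1)+k\tau d .
\]
Averaging over $jm\le k<(j+1)m$ gives
\[
 \Delta_{j+1}((j+1)m)\le m^{-1}\Delta_j(jm)+K\tau d\qquad(1\le j\le J).
\]
Since $\Delta_1(m)\le\sigma(W)\le6Bd$, we deduce that $\Delta_{J+1}(K)\le7Bd/M$.

Now take $F=W^{\wedge(J+1)}$. Parts (2) and (3) of Lemma \ref{lem:basic}, together with \eqref{eq:Wgrowth} and $K\le4^J$, give
\begin{align*}
 h(F)&\ge h(W)-J\sigma(W)\ge h_0-8JBd,\\
 h(F^{*M})&\le h(W^{*K})+M\Delta_{J+1}(K)\le h_0+13JBd .
\end{align*}
It takes $\log M=J^2$ doublings to pass from $F$ to $F^{*M}$. Hence some $X=F^{*2^i}$ with $0\le i<J^2$ has $\sigma(X)\le21Bd/J\le d/2$. Its entropy lies between the two displayed bounds, so $B'=13JB$ suffices.
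\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weak}]
Take $(U,V)$ from Lemma \ref{lem:pair}. Fix an absolute constant $B\ge6$ with $h(U)\ge h_0-Bd$, and let $K,B',\delta$ be given by Lemma \ref{lem:decrement}. These are absolute constants.

If $c$ is sufficiently small, the two mutual informations in Lemma \ref{lem:pair} are at most $\delta d$. Moreover, rounding $16k$ up to a power of two and using Lemma \ref{lem:words}, we have for $k\le K$
\[
 h(V^{*k})\le h_0+(5+\log k)d+O_K(cd)\le h_0+Bd\log(2k).
\]
So Lemma \ref{lem:decrement} applies. The ensemble $X$ that it provides satisfies
\[
 d/2\ge\sigma(X)\ge d-cB'd
\]
by \eqref{eq:min}. As $d>0$, this is impossible for $c<1/(2B')$.
\end{proof}

\section{Proof of Proposition \ref{prop:strong}}\label{sec:boost}

Fix the constant $c$ of Proposition \ref{prop:weak}. Say that $\eta$ is \emph{valid up to $u$} if every invariant $X$ with $h(X)\le u$ satisfies
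\[
 h(X^-)\le\eta h(X),\qquad\text{or equivalently}\qquad h(X^+)\ge(2-\eta)h(X).
\]
For admissible $A$, we have proved that $1-c$ is valid up to $\frac12\log q$.

\begin{lemma}\label{lem:boost}
There is an absolute constant $c_1\in(0,1)$ such that, if $\eta\in(0,1-c]$ is valid up to $2u$, then $\eta-c_1\eta^2$ is valid up to $u$.
\end{lemma}
\begin{proof}
Let $X$ be invariant with $0<h_1:=h(X)\le u$. Put
\[
 f_n=h(X^{\wedge n})/h_1,\qquad b_j=f_{2^j},\qquad e_j=\eta b_j-b_{j+1}.
\]
Validity gives $e_j\ge0$ and $b_j\le\eta^j$. Our aim is to show that $e_0\gg\eta^2$.

For $F=X^{\wedge2^j}$ we have $h(F^+)\le2u$, so Lemma \ref{lem:basic}(4) gives $h(F^{-+})\le\eta h(F^+)$. In other words $2b_{j+1}-b_{j+2}\le\eta(2b_j-b_{j+1})$, that is, $e_{j+1}\le2e_j$. Therefore
\[
 \eta^j-b_j=\sum_{i<j}\eta^{j-1-i}e_i\le2^je_0 .
\]
It thus suffices to find absolute constants $\eta_0>0$ and $J$ such that $b_2\le\eta^2/2$ when $\eta\le\eta_0$, and $b_J\le\eta^J/2$ when $\eta_0\le\eta\le1-c$.

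\emph{Small $\eta$.} Let $F$ be invariant with $0<h(F)\le h_1$. Put $k=\lceil\log(h_1/h(F))\rceil$ and $M=2^k$, so that $h_1\le Mh(F)<2h_1$. Applying validity $k$ times gives
\[
 h(F^{*M})\ge(2-\eta)^kh(F)\ge(1-k\eta)Mh(F).
\]
Applying it to the mixture of $X$ and $F^{*M}$, as in Lemma \ref{lem:basic}(5), gives $h(X\wedge F^{*M})\le2\eta Mh(F)$. By parts (1) and (2) of that lemma,
\[
 \bigl(1-(k+2)\eta\bigr)Mh(F)\le h(X+F^{*M})-h_1\le M\bigl(h(F)-h(F\wedge X)\bigr).
\]
Thus $h(F\wedge X)\le(k+2)\eta h(F)$. Taking $F=X^{\wedge n}$, we obtain
\[
 f_{n+1}\le\bigl(3+\log(1/f_n)\bigr)\eta f_n\qquad\text{whenever }f_n>0.
\]
If $b_2=f_4>\eta^2/2$, then also $f_2,f_3>\eta^2/2$. The cases $n=2,3$ and the bound $f_2\le\eta$ then give
\[
 \eta^2/2<f_4\le\bigl(4+2\log(1/\eta)\bigr)^2\eta^3 .
\]
This is false when $\eta$ is at most a suitable absolute constant $\eta_0$.

\emph{The range $\eta_0\le\eta\le1-c$.} Suppose that $J\ge1$ and $b_J>\eta^J/2$. Put
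\[
 n=2^J,\qquad F=X^{\wedge n},\qquad k=\Bigl\lceil\frac{2+J\log(1/\eta)}{\log(2-\eta)}\Bigr\rceil .
\]
Each doubling multiplies the entropy by at least $2-\eta$ as long as it is below $2h_1$. Hence $h(F^{*2^k})\ge2h_1$. Parts (2) and (3) of Lemma \ref{lem:basic} now give
\[
 1\le2^k(f_n-f_{n+1})\le2^k\,\frac{f_{n/2}}{n/2}\le2^k(\eta/2)^{J-1}.
\]
Taking logarithms, we find that $J\gamma(\eta)\le O(1)$ uniformly in the present range, where
\[
 \gamma(\eta)=\log\frac2\eta-\frac{\log(1/\eta)}{\log(2-\eta)}
 =\frac{1-\log v\,\log(1-v)}{\log(2-\eta)},\qquad v=\frac\eta2 .
\]
On $(0,\frac12)$, the derivative of $\log v\log(1-v)$ has the sign of $(1-v)\log(1-v)-v\log v$. The latter is strictly concave and tends to zero at both endpoints, so it is positive. Therefore $\log v\log(1-v)<1$ for $v<\frac12$. It follows that $\gamma$ has a positive minimum on $[\eta_0,1-c]$. We obtain a contradiction when $J$ is a sufficiently large absolute constant.
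\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:strong}]
Define $\eta_1=1-c$ and $\eta_{n+1}=\eta_n-c_1\eta_n^2$. By Lemma \ref{lem:boost}, $\eta_n$ is valid up to $2^{-n}\log q$. Since $\eta_{n+1}^{-1}\ge\eta_n^{-1}+c_1$, we have $\eta_n\le1/(c_1n)$. For $L\ge2$, take $n=\lfloor\log L\rfloor$. For $1\le L<2$, the assertion is trivial once $C_0\ge2$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Generalization to invariant sets}\label{sec:general}

When $A$ is admissible, one summand may be any $A$-invariant set and the other may be arbitrary.

\begin{theorem}\label{thm:general}
Let $A$ be admissible and $L\ge1$. If $E,B\subseteq\F_q$ are nonempty, $AE=E$ and $|E||B|\le q^{2/L}$, then
\[
 |E+B|\ge(|E||B|)^{1-2C_0/\log(2L)} .
\]
\end{theorem}
\begin{proof}
Let the labels of $X$ and $Y$ be the uniform distributions on $aE$ and $bB$, where $a,b$ are independent and uniform in $\Gamma$. With probability at least $1/2$ we have $a/b\in A$, and then $aE+bB=b(E+B)$. Hence
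\[
 h(X\wedge Y)=h(X)+h(Y)-h(X+Y)\ge\frac12\log\frac{|E||B|}{|E+B|}.
\]
On the other hand, Proposition \ref{prop:strong} applies to the mixture in Lemma \ref{lem:basic}(5). It gives $h(X\wedge Y)\le C_0\log(|E||B|)/\log(2L)$.
\end{proof}

Here the dependence on $L$ is best possible apart from the constant.

\begin{example}
Let $p=2$, $N=3^n$ and $q=4^N$, and let $\zeta$ have order $3N$. Since $2$ is a primitive root modulo $3N$, the group $A=\langle\zeta\rangle$ generates $\F_q$, and $1,\zeta,\dots,\zeta^{N-1}$ is a basis over $\F_4$. Multiplication by $\zeta$ preserves Hamming weight in this basis, because $\zeta^N\in\F_4$.

Fix a small $\lambda>0$, and let $E$ be the Hamming ball of radius $\lfloor\lambda N\rfloor$ about zero. Then $E+E$ is the ball of twice that radius. For large $N$, Stirling's formula gives
\[
 \log|E|\asymp N\lambda\log(1/\lambda),\qquad \log\bigl(|E|^2/|E+E|\bigr)\asymp N\lambda .
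\]
Writing $|E|=q^{1/L}$, we obtain $|E+E|\le|E|^{2-c_2/\log(2L)}$ with an absolute constant $c_2>0$.
\end{example}

\end{document}
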